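# Kolyvagin's theorem for diagonal cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if the $p$-adic Abel–Jacobi image of the Gross–Kudla–Schoen cycle is nonzero, then the Bloch–Kato Selmer group of an irreducible triple product of non-CM modular forms has dimension one. There is no condition on $p$, on the level, or on the residual representations. At ordinary primes we also prove the Bloch–Kato conjecture in analytic rank zero for unbalanced triple products, under the hypotheses of the known explicit reciprocity law. No Euler system is known in these settings. We replace ring class fields by Taylor–Wiles covers, and we deform the extension defined by the cycle.

## 1. Introduction

Norm relations for special cycles are proved in order to bound Selmer groups. Boumasmoud [Bo] established horizontal relations for unitary Gan–Gross–Prasad cycles. Lai and Skinner [LS] built an Euler system from these cycles. Using work of Jetchev–Nekovář–Skinner, they deduced under a big image hypothesis that a nonzero cycle class spans the Selmer group. See also [LTXZZ].

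This method needs self-dual twists by ring class characters. The diagonal cycle of Gross, Kudla and Schoen [GK, GS], which is the Gan–Gross–Prasad cycle for $\mathrm{SO}(3)\times \mathrm{SO}(4)$, has no such twists. This is a well-known obstacle [CFL, §1.1]. The best previous results are the following.

* Y. Liu [L1] proved the rank zero and rank one statements for the *twisted* triple product of an elliptic curve over $\mathbf Q$ and one over a real quadratic field, for almost all $p$. He treated rank zero for cubic triple products of elliptic curves in [L2].
* H. Wang [Wa] treated symmetric cubes of weight two forms under residual hypotheses.
* When one of the forms has complex multiplication (CM), there is an anticyclotomic Euler system [ACR, CD].
* For unbalanced weights and nonzero central value, the classes of [DR, BSV] control the image of the Selmer group in local cohomology at $p$. This bounds Mordell–Weil groups but not Tate–Shafarevich groups.

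### Results

Let $F$ be totally real. Let $B/F$ be a quaternion algebra split at exactly one real place; $M_2(\mathbf Q)$ is allowed. Let $f_1,f_2,f_3$ be cuspidal newforms that transfer to $B^\times$ and whose characters have trivial product. Assume that all three have parallel weight $2$, or that $F=\mathbf Q$ and the weights $k_i\ge2$ are balanced (each is less than the sum of the other two).

Let $V\cong V^*(1)$ be the self-dual twist of the tensor product of their $p$-adic Galois representations, with a sufficiently large coefficient field. Let $\kappa\in H^1_f(F,V)$ be the diagonal class for any level and any test vectors (§4.1).

**Theorem A.** *Let $p$ be any prime. Assume that no $f_i$ has CM, or that $V$ is irreducible and some $f_i$ does not have CM. If $\kappa\ne0$, then $\kappa$ comes from an irreducible subrepresentation $V_\kappa\subset V$, and*
$$H^1_f(F,V)=\operatorname{Hom}_{G_F}(V_\kappa,V)\cdot\kappa .$$
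*In particular, if $V$ is irreducible, then $\kappa\neq0$ implies $\dim H^1_f(F,V)=1$.*

For non-CM forms, $V$ is irreducible as soon as no two of them are twists of each other. The reducible cases include symmetric cubes in all even weights.

For the next theorem, let $f,g,h$ be cuspidal newforms over $\mathbf Q$ of weights $k\ge l+m$, with $l,m\ge1$, whose characters have trivial product. Let $p\ge5$ be a prime not dividing the levels, at which all three forms are ordinary. We impose the standing hypotheses of [BSV, §1]:

* $\bar\rho_f$ is absolutely irreducible and $p$-distinguished;
* the gcd of the levels is squarefree, and all finite local root numbers of the triple product are $+1$;
* any form of weight one is $p$-regular and is not induced from a real quadratic field in which $p$ splits.

**Theorem B.** *Suppose in addition that $f$ does not have CM and that $V$ is irreducible. Then*
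$$L\big(f\otimes g\otimes h,\tfrac{k+l+m-2}{2}\big)\ne0\quad\Longrightarrow\quad H^1_f(\mathbf Q,V)=0 .$$

Take weights $(2,1,1)$, with $f$ attached to a non-CM elliptic curve $A$ and $\varrho=\rho_g\otimes\rho_h$ irreducible. Under the hypotheses above, **$L(A,\varrho,1)\neq0$ implies that the $\varrho$-part of the $p$-primary Tate–Shafarevich group of $A$ is finite.** Darmon and Rotger [DR] proved the corresponding statement for the Mordell–Weil group.

The method also applies in the setting of [Bo, LS]. Let $E/F$ be a CM extension, and let $E[\ell]$ be the ring class field of conductor $\ell$.

**Theorem C.** *Let $W$ be an absolutely irreducible representation of $G_E$, pure of weight $-1$, with $W^c\cong W^*(1)$ and $W^c\not\cong W$. Let $W^\circ$ be a stable lattice, and let $c_1\in H^1(E,W^\circ)$ be non-torsion. Suppose that for all but finitely many split primes $\ell=\lambda\bar\lambda$ there is a class $c_\ell\in H^1(E[\ell],W^\circ)$, de Rham above $p$, whose corestriction to $E$ is $\det(1-\mathrm{Fr}_\lambda|W)\,c_1$. Then $\dim H^1_f(E,W)=1$.*

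Unitary Gan–Gross–Prasad cycles provide such classes, under the hypothesis on cohomology made in [LS]. So when $W^c\not\cong W$, the rank one theorem of [LS] needs only irreducibility. In particular, no element $\sigma$ with $\dim W/(\sigma-1)W=1$ is required.

These results concern ranks. We do not bound the orders of Tate–Shafarevich groups, and we do not relate $\kappa$ to the central derivative.

### Method

The class $\kappa$ defines an extension $\mathcal E$ of the trivial representation by $V$. A norm relation for diamond operators (Proposition 4.1) shows that $\mathcal E$ deforms to first order at every suitable Taylor–Wiles prime. Global duality then forces $\kappa$ to generate the Selmer group (Theorem 2.1). Kolyvagin's derivative classes are not used.

Several ideas come from elsewhere.

* Ramified deformation classes were used to bound *adjoint* Selmer groups by Wiles [Wi, Ch. 3], Kisin [K1] and Khare–Patrikis [KP].
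* Working with ultraproducts up to bounded torsion follows Scholze, Pan and Newton–Thorne [NT].
* OpenAI's announced $p$-converse theorem, explained in [BT], chooses Frobenius elements so that Selmer classes fail to lift along tame ring class characters.
* Our auxiliary cycle is a tame analogue of the twisted diagonals of [DR].

## 2. A criterion for rank one

### 2.1. Conventions

Let $L/\mathbf Q_p$ be finite with ring of integers $O$. We enlarge $L$ freely, so that irreducible means absolutely irreducible. The representation $L(1)$ has Hodge–Tate weight $1$ and weight $-2$.

A representation $W$ of $G_F$ is *pure of weight $w$* if it is unramified almost everywhere, de Rham above $p$, and its Weil–Deligne representation at every finite place is pure of weight $w$. The representations attached to our newforms are pure [Ca, Sa, Bl]. If $w<0$, then $H^0(F_v,W)=0$ for all finite $v$, and $D_{\rm cris}(W)^{\varphi=1}=0$ above $p$.

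We use two standard facts [BK, §3; FPR, II.2].

**(BK)** Let $v\mid p$, let $W$ be de Rham, and put $t_v(W)=\dim_L D_{\rm dR}(W)/\mathrm{Fil}^0$. Then $h^1_f(F_v,W)=h^0(F_v,W)+t_v(W)$ and $H^1_f(W)^\perp=H^1_f(W^*(1))$. If $D_{\rm cris}(W^*(1))^{\varphi=1}=0$, then $H^1_g(W)=H^1_f(W)$.

**(PT)** Choose subspaces $\mathcal L_v\subset H^1(F_v,W)$ for $v\mid p$, and impose the unramified conditions elsewhere. Then
$$h^1_{\mathcal L}(W)-h^1_{\mathcal L^\perp}(W^*(1))=h^0(W)-h^0(W^*(1))+\sum_{v\mid p}\big(\dim\mathcal L_v-h^0(F_v,W)\big)-\sum_{v\mid\infty}h^0(F_v,W).$$

Fix a nonprincipal ultrafilter on the positive integers. "Almost all $n$" and "$\lim$" refer to it.

### 2.2. The criterion

Let $(\rho,V)$ be semisimple and pure of weight $-1$, with a perfect equivariant pairing $\langle\,,\rangle:V\times V\to L(1)$. Let $S$ be a finite set of places containing those above $p\infty$ and those where $V$ ramifies. Write $G_S$ for the Galois group of the maximal extension of $F$ unramified outside $S$.

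Let $\kappa:G_S\to V$ be a cocycle with nonzero class. Let $\mathfrak a\subset\operatorname{End}V$ be a subrepresentation with $\mathfrak a^{G_S}=0$. The group $G_S$ acts on $\mathcal E=V\oplus L$ by $\tilde\rho=\left(\begin{smallmatrix}\rho&\kappa\\0&1\end{smallmatrix}\right)$. Consider the subrepresentation
$$M=\Big\{\begin{pmatrix}X&v\\0&0\end{pmatrix}:X\in\mathfrak a,\ v\in V\Big\}\subset\operatorname{End}\mathcal E,\qquad g(v,X)=\big(gv-(gX)\kappa(g),\,gX\big).$$
There are exact sequences
$$0\to V\to M\to\mathfrak a\to0,\qquad 0\to\mathfrak a^*(1)\to M^*(1)\to V\to0 ,$$
and $\mathfrak a^*(1)$ is pure of weight $-2$. Fix a stable lattice $M^\circ\subset M$.

**Definition.** A *tame cocycle $x$ at $\sigma\in G_S$* consists of:

* primes $\ell_n\notin S$ with $N\ell_n\equiv1\bmod p^n$, and decomposition groups at $\ell_n$ whose Frobenius elements $\sigma_n\in G_S$ tend to $\sigma$;
* continuous cocycles $x_n:G_{S\cup\ell_n}\to M^\circ/p^n$.

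Let $\tau_n$ generate tame inertia at $\ell_n$. The *residue* of $x$ is $\operatorname{res}x=\lim x_n(\tau_n)$. It lies in $M^\sigma$, by the tame relation. For $v\mid p$ put $x_v=\lim x_n|_{G_{F_v}}$. This is a continuous cocycle, because $G_{F_v}$ is topologically finitely generated and so has only finitely many cocycles with values in $M^\circ/p^m$.

Fix a finite Galois extension $F'/F$ unramified outside $S$. Let $G'\subset G_S$ be the subgroup fixing $F'(\mu_{p^\infty})$, and put $G_0=G'\cap\ker\rho$.

The Lie algebra of $G_S/G_0$ is reductive. It acts semisimply on $V$ and on $\mathfrak a^*(1)$, and by purity it has no invariants there. Its $H^1$ with these coefficients therefore vanishes, and by Lazard's comparison theorem so does that of $G_S/G_0$. Hence
$$\text{restriction to }G_0\text{ is injective on }H^1(G_S,V)\text{ and on }H^1(G_S,\mathfrak a^*(1)).\tag{1}$$
Let $V_\kappa$ be the span of $\kappa(G_0)$. By (1) it is a nonzero subrepresentation, and $\kappa$ comes from $H^1(G_S,V_\kappa)$. Put
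$$\Phi=\{\phi\in\operatorname{Hom}_{G_S}(V_\kappa,V):\ \langle Xv,\phi w\rangle=\langle Xw,\phi v\rangle\ \text{ for all } X\in\mathfrak a,\ v,w\in V_\kappa\}.$$

**Theorem 2.1.** *Let $\Sigma\subset G'$ be stable under conjugation by $G_S$ and under multiplication by $G_0$. Let $\mathcal L_v\subset H^1(F_v,M)$ be subspaces, for $v\mid p$. Assume:*

* *(a) $\mathfrak aV'=V$ for every nonzero subrepresentation $V'\subset V$;*
* *(b) $V^\sigma=0$ for all $\sigma\in\Sigma$, and $\sum_{\sigma\in\Sigma}\mathfrak a^\sigma=\mathfrak a$;*
* *(c) $\sum_{v\mid p}(\dim\mathcal L_v-h^0(F_v,M))\le\sum_{v\mid\infty}h^0(F_v,M)$;*
* *(d) for each $\sigma\in\Sigma$, the space $\mathfrak a^\sigma$ is spanned by the images of the residues of tame cocycles $x$ at $\sigma$ with $[x_v]\in\mathcal L_v$ for all $v\mid p$.*

*Then $h^1_{\mathcal L}(F,M)\le\dim\Phi$.*

*Proof.* We have $h^0(F,M)=0$. By (PT) and (c), it suffices to embed $H^1_{\mathcal L^\perp}(F,M^*(1))$ in $\Phi$. Let $y$ be a cocycle representing a class in this group, scaled to take values in the lattice dual to $M^\circ$.

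*Step 1: $y(\sigma)$ annihilates $M^\sigma$ for all $\sigma\in\Sigma$.* Let $x$ be as in (d). The local invariants of $x_n\cup y$ sum to zero in $O/p^n$, and they vanish outside $S\cup\ell_n$.

At a finite place $v\nmid p$, the group $H^1_{\rm ur}(F_v,M^*(1))$ has dimension $h^0(F_v,M^*(1))=0$. So the integral class $y_v$ is torsion. It is also torsion at infinite places. The invariants at these places of $S$ therefore tend to $0$. At $v\mid p$ they tend to $\langle x_v,y_v\rangle=0$.

At $\ell_n$ the class $y$ is unramified, so the invariant is a unit times $\langle x_n(\tau_n),y(\sigma_n)\rangle$. Hence $\langle\operatorname{res}x,y(\sigma)\rangle=0$. Since $V^\sigma=0$, the map $M^\sigma\to\mathfrak a^\sigma$ is bijective. By (d) the residues span $M^\sigma$.

*Step 2: $y$ vanishes on $G_1=\{g\in G_0:\kappa(g)=0\}$.* An element $g\in G_1$ acts trivially on $M$ and on $M^*(1)$. So $M^{g\sigma}=M^\sigma$ and $y(g\sigma)=y(g)+y(\sigma)$. By Step 1, $y(g)$ annihilates the subrepresentation $M'=\sum_{\sigma\in\Sigma}M^\sigma$.

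By (b), $M'$ surjects onto $\mathfrak a$. For $h\in G_0$ we have $(h-1)(v,X)=(-X\kappa(h),0)$. Thus $M'\supset\mathfrak aV_\kappa=V$. So $M'=M$ and $y(g)=0$.

*Step 3: the embedding.* Write $y=(b,s)$, with $b$ valued in $\mathfrak a^*(1)$ and $s$ valued in $V$. For $g,h\in G_0$ the cocycle relation reads
$$s(gh)=s(g)+s(h),\qquad b(gh)(X)=b(g)(X)+b(h)(X)+\langle X\kappa(g),s(h)\rangle .$$
The group $G_0/G_1$ is abelian, so Step 2 gives $y(gh)=y(hg)$. Therefore
$$\langle X\kappa(g),s(h)\rangle=\langle X\kappa(h),s(g)\rangle\qquad(g,h\in G_0,\ X\in\mathfrak a).\tag{2}$$
If $\sum\gamma_i\kappa(g_i)=0$ with $\gamma_i\in L$ and $g_i\in G_0$, then (2) shows that $\sum\gamma_is(g_i)$ is orthogonal to $\mathfrak aV_\kappa=V$, and hence is zero. So $s=\phi\circ\kappa$ on $G_0$ for a unique linear map $\phi:V_\kappa\to V$. This map is equivariant, depends only on the class of $y$, and lies in $\Phi$ by (2).

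Suppose $\phi=0$. By (1) we can change $y$ by a coboundary so that $s=0$. Then $b$ is a cocycle, and $b|_{G_0}$ is a continuous equivariant homomorphism from $G_0/G_1\cong\kappa(G_0)\subset V$ to $\mathfrak a^*(1)$. It vanishes because the weights differ. By (1) the class of $y$ is zero. ∎

**Corollary 2.2.** *Suppose that $\kappa\in H^1_f(F,V)$ and that*
$$\sum_{v\mid p}t_v(\mathfrak a)=\sum_{v\mid\infty}h^0(F_v,\mathfrak a).\tag{3}$$
*If (a), (b) and (d) hold with $\mathcal L_v=H^1_g(F_v,M)$, then $V_\kappa$ is irreducible and $H^1_f(F,V)=\operatorname{Hom}_{G_F}(V_\kappa,V)\cdot\kappa$.*

*Proof.* The representation $M$ is de Rham, and $\mathcal L_v=H^1_f(F_v,M)$ by purity and (BK). Applying (PT) to $V\cong V^*(1)$ shows that $V$ also satisfies (3). Hence so does $M$, and this gives (c). Now
$$\dim\operatorname{Hom}_{G_F}(V_\kappa,V)\le h^1_f(F,V)\le h^1_{\mathcal L}(F,M)\le\dim\Phi .$$
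The first inequality holds because $\phi\mapsto\phi_*\kappa$ is injective, as one sees on $G_0$. The second holds because $\mathfrak a^{G_S}=0$. So equality holds throughout, and every equivariant $\phi$ lies in $\Phi$.

Suppose $V_\kappa=V'\oplus V''$ with both summands nonzero. Taking for $\phi$ the projection to $V''$ gives $\langle\mathfrak aV',V''\rangle=0$. This contradicts (a). ∎

The elements $\sigma$ that we need always exist.

**Lemma 2.3.** *Let $W=\bigoplus W_j$ be semisimple, where $W_j$ is pure of weight $w_j$ and $-w_j/2$ is not a Hodge–Tate weight of $W_j$. For every finite extension $F'/F$ there is $\sigma\in G_{F'(\mu_{p^\infty})}$ none of whose eigenvalues on $W$ is a root of unity.*

*Proof.* Regard $W$ as a $\mathbf Q_p$-representation. Let $\mathfrak g$ be the reductive Lie algebra of the image of $G_F$ in $\mathrm{GL}(W\oplus\mathbf Q_p(1))$. Let $\nu:\mathfrak g\to\mathbf Q_p$ be the derivative of the cyclotomic character. It suffices to find $X\in\ker\nu$ that is invertible on $W$: we then lift $\exp(p^aX)$ for large $a$.

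Suppose there is no such $X$. Then some weight of a Cartan subalgebra of $\mathfrak g\otimes\mathbf C_p$, on some $W_j$, vanishes on the kernel of $\nu$. This weight equals $r\nu$ for a scalar $r$. Since conjugates of the Cartan subalgebra are dense, $\det(X-r\nu(X)\,|\,W_j)=0$ for all $X\in\mathfrak g\otimes\mathbf C_p$.

The Sen operator lies in $\mathfrak g\otimes\mathbf C_p$ [Se], so $r$ is a Hodge–Tate weight of $W_j$. Now take for $X$ the logarithm of a power of $\mathrm{Fr}_v$, at a good place $v$. We find that $\mathrm{Fr}_v$ has an eigenvalue on $W_j$ equal to $(Nv)^r$ times a root of unity. So $w_j=-2r$, a contradiction. ∎

## 3. Limits up to bounded torsion

For a sequence of $O$-modules $P_n$, let $[P_n]$ be their ultraproduct with $p$ inverted. This functor is exact. We have $[P_n]=0$ exactly when one power of $p$ kills almost all $P_n$.

The ring $R=[O/p^n]$ is a local $L$-algebra with residue map $\lim:R\to L$. If $P$ is finitely generated over $O$, then $[P/p^n]=P\otimes_O R$. Below, $C$ denotes a constant independent of $n$.

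Suppose the $P_n$ are finite $O/p^n$-modules and $[P_n]$ is free of rank $d$ over $R$. After scaling, a basis is represented by maps
$$\iota_n:(O/p^n)^d\to P_n,\quad\text{with kernel and cokernel killed by }p^C\text{ for almost all }n.\tag{4}$$

**Lemma 3.1.** *Suppose moreover that the $P_n$ are $G_{F_v}$-modules, where $v\mid p$. Then $[P_n]\otimes_RL$ is a continuous representation. It is de Rham if the $P_n$ are quotients of lattices in representations that are semistable over one fixed finite extension of $F_v$ and have Hodge–Tate weights in one fixed interval.*

*Proof.* By (4), $p^CP_n$ is generated by $d$ elements and has $(O/p^{n-2C})^d$ as a subquotient. So $P_n'=p^CP_n/p^{n-C}P_n$ is free of rank $d$ over $O/p^{n-2C}$.

Choose bases of the $P'_n$. There are finitely many continuous homomorphisms $G_{F_v}\to\mathrm{GL}_d(O/p^m)$ for each $m$. So the limit of the $P'_n$ is a continuous representation $P'$ on $O^d$, with $P'/p^m\cong P_n'/p^m$ for almost all $n$. The natural surjection $[P_n]\otimes_RL\to P'[1/p]$ is an isomorphism, by dimensions.

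The last assertion now follows from T. Liu's theorem [TL]: a lattice is semistable if each of its reductions modulo $p^m$ is a subquotient of a lattice in a semistable representation with Hodge–Tate weights in a fixed interval. ∎

Keep the notation of §2.2, and let the primes $\ell_n$ be as in the definition of a tame cocycle at $\sigma$. Put $\mathcal G=\prod_nG_{S\cup\ell_n}$ and $\tau=(\tau_n)\in\mathcal G$.

**Lemma 3.2.** *Let $Q_n$ be finite $G_{S\cup\ell_n}$-modules over $(O/p^n)[\epsilon]/\epsilon^2$. Let $z_n$ be cocycles with values in $Q_n$, inducing $z:\mathcal G\to[Q_n]$. Suppose that $[Q_n]\cong V\otimes R[\epsilon]/\epsilon^2$ in such a way that:*

* *$\mathcal G$ acts by $(1+\epsilon c(g))\rho(g)$, with $c(g)\in\mathfrak a\otimes R$;*
* *$z\bmod\epsilon$ is cohomologous to $\gamma\kappa$ for some $\gamma\in L^\times$.*

*Then there is a tame cocycle $x$ at $\sigma$ whose residue maps to $p^C\lim c(\tau)\in\mathfrak a$. For $v\mid p$, the cocycle $p^{-C}x_v$ classifies the first-order deformation of $\mathcal E|_{G_{F_v}}$ given by $\bar V=[Q_n]\otimes_RL$ and $\bar z=\gamma^{-1}\lim z$. If the extension of $L$ by $\bar V$ defined by $\bar z$ is de Rham, then $[x_v]\in H^1_g(F_v,M)$.*

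*Proof.* After subtracting a coboundary we have $z\equiv\gamma\kappa\bmod\epsilon$. Then
$$\begin{pmatrix}(1+\epsilon c)\rho&\gamma^{-1}z\\0&1\end{pmatrix}=(1+\epsilon\xi)\tilde\rho$$
for a cocycle $\xi:\mathcal G\to M\otimes R$ lifting $c$.

By (4), the maps $\iota_n$ have inverses up to a fixed power of $p$. So a fixed $p$-power multiple of $\xi$ is represented by continuous functions $x_n:G_{S\cup\ell_n}\to M^\circ/p^n$. Choose $g_n,h_n$ for which the defect $x_n(g_nh_n)-x_n(g_n)-g_nx_n(h_n)$ has maximal order. This sequence of defects is zero in $M\otimes R$, so its order is bounded for almost all $n$. Multiplying once more by a fixed power of $p$ makes almost all $x_n$ cocycles. Replace the others by $0$.

For the last assertion, the deformation of $\mathcal E$ over $L[\epsilon]/\epsilon^2$ is a quotient of two copies of the given extension, so it is de Rham. Its class therefore dies in $H^1(F_v,B_{\rm dR}\otimes\operatorname{End}\mathcal E)$. Since $\operatorname{End}\mathcal E$ is de Rham, $B_{\rm dR}\otimes M$ is an equivariant direct summand of $B_{\rm dR}\otimes\operatorname{End}\mathcal E$. So $[x_v]\in H^1_g(F_v,M)$. ∎

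## 4. Deforming the diagonal cycle

### 4.1. The diagonal class

Let $Y/F$ be the Shimura curve for $B^\times$ of a sufficiently small level $K=K^pK_p$. If $B=M_2(\mathbf Q)$, this is the open modular curve.

Let $\mathcal F_i$ be the sheaf attached to a $K_p$-stable lattice in a determinant twist of $\mathrm{Sym}^{k_i-2}$. Since the weights are balanced, we can choose the twists so that $\mathcal F_1\otimes\mathcal F_2\otimes\mathcal F_3$ has a section $\mathrm{Det}$ given by a nonzero $\mathrm{GL}_2$-invariant vector. In weights $(2,2,2)$ we take constant sheaves and $\mathrm{Det}=1$. The section $\mathrm{Det}$ is preserved by pullback along degeneracy maps away from $p$.

*Test vectors* are nonzero Galois-equivariant maps $\varphi_i:H^1(\bar Y,\mathcal F_i)\to V_i$ that factor through the $f_i$-isotypic part. Here $V_i$ is two-dimensional, and $V=V_1\otimes V_2\otimes V_3(2)$. Let $V_i^\circ$ be the image of $\varphi_i$.

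By multiplicity one, the $f_i$-isotypic part is $V_i\otimes\pi_i^K$, where $\pi_i^K$ is a simple module for the full Hecke algebra of level $K$. So this algebra contains an element $\mathbf t_i$ with $\varphi_i\mathbf t_i=\varphi_i$ that acts on $H^*(\bar Y,\mathcal F_i)\otimes L$ as a projector onto *one* copy of $V_i$.

Choose an ideal $\mathfrak N$ divisible by $p$, the discriminant of $B$, the level of $K$, and the primes involved in the $\mathbf t_i$. Let $F'$ be the narrow ray class field modulo $\mathfrak N$. Fix a prime $\mathfrak q\nmid\mathfrak N$ that splits completely in $F'$, and let $S$ be the set of places dividing $\mathfrak{Nq}\infty$.

Let $\ell\notin S$ split completely in $F'$, and suppose $q=N\ell\equiv1\bmod p^{n+1}$. Let $Y_0$ be the curve with additional Iwahori level at $\ell$. Let $\Delta$ be the quotient of $\mathbf F_q^\times$ of order $p^{n+1}$. The character $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\mapsto a/d\in\Delta$ of the Iwahori subgroup defines an étale $\Delta$-cover $Y_\Delta\to Y_0$.

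For each $i$ there is an operator $e_i$, independent of $\ell$ and $n$, with nonzero eigenvalue on $f_i$, that kills the geometric $H^0$ and $H^2$ of $\mathcal F_i$ on $Y$, $Y_0$ and $Y_\Delta$.

* If $k_i>2$, a power of $p$ will do. Indeed, by strong approximation the closure of the geometric monodromy group does not depend on the level away from $p$. This also bounds the exponent of the torsion in $H^1$.
* If $k_i=2$, take $e_i=T_{\mathfrak q}^2-(N\mathfrak q+1)^2$, with $T_{\mathfrak q}$ normalized as for the constant sheaf. This works because $\mathfrak q$ permutes the geometric components with order at most $2$. In this case $H^1$ is torsion-free.

By the Künneth formula, a fixed power $e$ of $e_1\otimes e_2\otimes e_3$ kills the geometric $H^4$ of $\mathcal F=\mathcal F_1\boxtimes\mathcal F_2\boxtimes\mathcal F_3$ on any product $X$ of three of these curves.

If a Shimura curve $Z$ maps to $X$ by degeneracy maps away from $p$, let $\mathrm{cl}(Z)\in H^4(X,\mathcal F(2))$ be the pushforward of $\mathrm{Det}$. The Hochschild–Serre spectral sequence and the Künneth projection give a Galois cohomology class $\mathrm{AJ}(e\,\mathrm{cl}(Z))$. Its coefficients are the tensor product of the three groups $H^1/\text{torsion}$, twisted by $2$. This class is unramified outside $S\cup\ell$, because the coefficients are unramified there and have weights $\ge-1$.

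The **diagonal class** is
$$\kappa=e(f)^{-1}(\varphi_1\otimes\varphi_2\otimes\varphi_3)\,\mathrm{AJ}(e\,\mathrm{cl}(Y))\in H^1(F,V),$$
where $Y\subset Y^3$ is the diagonal and $e(f)$ is the eigenvalue of $e$ on $f_1\otimes f_2\otimes f_3$.

All these Abel–Jacobi classes are de Rham above $p$. Indeed, the corresponding extension is obtained by pullback and pushout from $H^3$ of the complement of the support of the cycle [Ja, §9]. Rationally, the coefficient sheaves are summands of Tate twists of the cohomology of abelian schemes. The étale cohomology of any variety is de Rham [K2]. By purity and (BK), we conclude that $\kappa\in H^1_f(F,V)$.

### 4.2. A norm relation for diamond operators

Let $d_1:Y_0\to Y$ be the map forgetting the level at $\ell$. Let $w$ be the Atkin–Lehner map, and put $d_2=d_1w$. Put $T=d_{2*}d_1^*$ and $T'=d_{1*}d_2^*$. Write $T_i,T_i'$ for their actions on the $i$-th factor of $Y^3$.

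Let $Z$ be the triple fibre product of $Y_0$ over $Y$, formed using $d_1$. Let $Y^\sharp\subset Z$ be the open and closed locus of triples $(x_1,x_2,x_3)$ of distinct points.

The group $\mathrm{PGL}_2(\mathbf F_q)$ acts simply transitively on triples of distinct points of $\mathbf P^1(\mathbf F_q)$. So $Y^\sharp$ is the Shimura curve whose level at $\ell$ consists of the matrices that are scalar modulo $\ell$. The projection $x_1:Y^\sharp\to Y_0$ therefore lifts to a map $\tilde x_1:Y^\sharp\to Y_\Delta$. We use the map
$$(\tilde x_1,\ d_2x_2,\ d_2x_3):Y^\sharp\longrightarrow Y_\Delta\times Y\times Y .$$

**Proposition 4.1.** *Push forward along $Y_\Delta\to Y_0\xrightarrow{d_j}Y$ in the first factor. Then $d_{1*}\mathrm{cl}(Y^\sharp)$ is divisible by $q-1$, and*
$$d_{2*}\mathrm{cl}(Y^\sharp)=\big(T_1T_2T_3-T_1T_1'-T_2T_2'-T_3T_3'+2(q+1)\big)\,\mathrm{cl}(Y).$$

*Proof.* Since $d_1x_1=d_1x_2$, the map $(d_1x_1,d_2x_2,d_2x_3)$ factors through the map forgetting $x_1$. The latter is étale of degree $q-1$ onto its image. This proves the first claim.

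Let $Z_{ij}\subset Z$ be the locus $x_i=x_j$, and let $Z_{123}$ be the locus where all three points agree. As cycles,
$$Y^\sharp=Z-Z_{12}-Z_{13}-Z_{23}+2Z_{123}.$$
Push forward by $d_2\times d_2\times d_2$. The curve $Z$ gives $T_1T_2T_3\,\mathrm{cl}(Y)$. The curve $Z_{12}$ gives the result of applying $d_{2*}d_1^*d_{1*}d_2^*$ to the third factor of the diagonal, which is $T_3T_3'\,\mathrm{cl}(Y)$. The other $Z_{ij}$ are similar. The curve $Z_{123}$ gives $(q+1)\,\mathrm{cl}(Y)$. ∎

An element $\sigma\in G'$ has determinant $1$ on each $V_i$. If $a_i$ is its trace on $V_i$, then factoring over the eigenvalues gives
$$(a_1a_2a_3-a_1^2-a_2^2-a_3^2+4)^2=\det(1-\sigma\,|\,V).\tag{5}$$
So, modulo $q-1$, the operator in Proposition 4.1 is a square root of the Euler factor.

### 4.3. The deformation

**Proposition 4.2.** *Let $\sigma\in G'$ satisfy $V^\sigma=0$ and have distinct eigenvalues $\alpha^{\pm1}$ on $V_1$. Suppose $\mathfrak a\supset\mathrm{ad}^0V_1$. Then there is a tame cocycle $x$ at $\sigma$ whose residue maps to a nonzero element of $(\mathrm{ad}^0V_1)^\sigma$, and which satisfies $[x_v]\in H^1_g(F_v,M)$ for all $v\mid p$.*

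*Proof.* A $p$-adic field has finitely many quadratic extensions, so one enlargement of $L$ ensures $\alpha\in L$ for every $\sigma$.

By Chebotarev's theorem, choose primes $\ell_n$ as in §4.1 whose Frobenius elements tend to $\sigma$. From now on $Y_0,Y_\Delta,Y^\sharp$ are formed with $\ell=\ell_n$. By compactness we may pass to a subsequence and renumber so that two congruences hold.

* The operator $T$ on $H^*(\bar Y,\mathcal F_1)$ is congruent modulo $p^n$ to a fixed endomorphism.
* The eigenvalues of $T$ and $T'$ on $f_i$ are congruent to $a_i$ modulo $p^n$. Here we use the Eichler–Shimura relation.

Let $\delta\in\Delta$ be the generator corresponding to $\tau_n$ under local class field theory. Put $\epsilon=\delta-1$ and
$$A_n=O[\Delta]/(p^n,\epsilon^3)=(O/p^n)[\epsilon]/\epsilon^3.$$
Through the cover $Y_\Delta\to Y_0$, we regard $O[\Delta]$-modules as sheaves on $Y_0$.

*Step 1: the old part.* Let $U=d_1^*d_{2*}-w_*$. This is the usual correspondence $U_\ell$ on $Y_0$. With coefficients $\mathcal F_1/p^n$ we have $q=1$, $w_*^2=1$ and $T=T'$, because $\ell$ splits in $F'$ and $q\equiv 1\bmod p^n$. Therefore
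$$d_{1*}U=d_{2*},\qquad d_{2*}U=Td_{2*}-d_{1*}.$$
So the map
$$\theta=(d_{1*},d_{2*}):H^i(\bar Y_0,\mathcal F_1/p^n)\to H^i(\bar Y,\mathcal F_1/p^n)^2$$
is $U$-equivariant if we let $U(x,y)=(y,Ty-x)$ on the target. On the target $U^2-TU+1=0$.

On $\ker\theta$ we have $U=-w_*$, so $U^2=1$ there. The composite $\theta\circ(d_1^*,d_2^*)$ has matrix $\left(\begin{smallmatrix}2&T\\T&2\end{smallmatrix}\right)$. So $\operatorname{coker}\theta$ is killed by $T^2-4=U^{-2}(U^2-1)^2$.

Now apply $[\ \cdot\ ]$. The target of $\theta$ becomes $H^i(\bar Y,\mathcal F_1)^2\otimes R$. It follows that $U$ satisfies a nonzero polynomial over $L$ on $[H^i(\bar Y_0,\mathcal F_1/p^n)]$. Since $\alpha^2\ne1$, the map $\theta$ is an isomorphism on generalized $\alpha$-eigenspaces.

Next take the part where $\mathbf t_1=1$. It vanishes for $i\neq1$. For $i=1$, we have $T=\alpha+\alpha^{-1}$ on the image of $\mathbf t_1$, so this part is identified with $V_1\otimes R$ by
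$$\psi=\varphi_1\circ(d_{2*}-\alpha^{-1}d_{1*}).$$
Note that $\psi U=\alpha\psi$ and $\psi\mathbf t_1=\psi$. So $\psi$ factors through the projection onto this part.

*Step 2: freeness.* The correspondences $U$ and $p^C\mathbf t_1$ lift $\Delta$-equivariantly to $Y_\Delta$. So $U$ and $\mathbf t_1$ act on the modules
$$[H^i(\bar Y_0,\mathcal F_1\otimes A_n/\epsilon^j)],\qquad j=1,2,3.$$
They commute with each other, with $\mathcal G$, with $\epsilon$, and with the long exact sequences relating different $j$.

By dévissage, $U$ satisfies a nonzero polynomial over $L$ on these modules, and so does $\mathbf t_1$ on the generalized $\alpha$-eigenspace of $U$. The generalized eigenspace for $(U,\mathbf t_1)=(\alpha,1)$ is thus a direct summand, cut out by a polynomial in $U$ and $\mathbf t_1$ with coefficients in $L$. By Step 1 it vanishes for $i\ne1$. On these summands the long exact sequences therefore become short exact sequences in degree $1$.

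Let $P$ be the summand for $i=1$ and $j=3$. Then $P/\epsilon P\cong V_1\otimes R$, and $\epsilon^2:P/\epsilon P\to P$ is injective. So $P$ is free of rank $2$ over $R[\epsilon]/\epsilon^3$.

*Step 3: comparison with characteristic zero.* Let $H_n=H^1(\bar Y_\Delta,\mathcal F_1)/\text{torsion}$; the torsion has bounded exponent. Let $J=(p^n,\epsilon^3)\subset O[\Delta]$. The cokernel of
$$H^1(\bar Y_\Delta,\mathcal F_1)\to H^1(\bar Y_0,\mathcal F_1\otimes A_n)$$
embeds in $H^2(\bar Y_0,\mathcal F_1\otimes J)$. This group is a quotient of $H^2(\bar Y_\Delta,\mathcal F_1)^2$, so it is killed by $e_1$. But $e_1$ is invertible on $P$. Hence $[H_n]\to P$ is surjective.

A fixed $p$-power multiple of this surjection is induced by Galois-equivariant $O[\Delta]$-linear maps $\beta_n:H_n\to H^1(\bar Y_0,\mathcal F_1\otimes A_n)$. Put $P_n=\beta_n(H_n)/\epsilon^2\beta_n(H_n)$. Then $[P_n]=P/\epsilon^2P$. Lift a basis of $V_1$ to $P$, and write the action of $\mathcal G$ on $P/\epsilon^2P$ as $(1+\epsilon c(g))\rho_1(g)$, where $\rho_1$ is the action on $V_1$.

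*Step 4: $c$ has trace zero.* The level of $Y_\Delta$ contains the scalar units at $\ell$. So the Eichler–Shimura relation and Chebotarev's theorem show that, for $g\in G_{F'}$, the operator $g+\det\rho_1(g)\,g^{-1}$ on $H_n$ commutes with $G_F$.

Let $\mathcal G'\subset\mathcal G$ be the subgroup fixing $F'$. For $g\in\mathcal G'$, the same operator on $P$ commutes with $\mathcal G$. By Burnside's theorem and Nakayama's lemma, $\mathcal G$ spans $\operatorname{End}P$, so the operator is scalar. By Cayley–Hamilton, $(\det(g|P)-\det\rho_1(g))\,g^{-1}$ is scalar too.

Thus $\det(g|P)=\det\rho_1(g)$ whenever $\lim\rho_1(g)$ is not scalar. Such elements generate $\mathcal G'$. So the homomorphism $\operatorname{tr}c:\mathcal G\to R$ vanishes on $\mathcal G'$. It vanishes on $\mathcal G$, because $\mathcal G/\mathcal G'$ has finite exponent.

*Step 5: $c$ is ramified.* We claim that
$$\tau_n+\tau_n^{-1}=\delta+\delta^{-1}\quad\text{on }H_n.\tag{6}$$
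It suffices to check this on each automorphic constituent of the part of $H_n\otimes\bar L$ where $\Delta$ acts by a character $\chi$.

If $\chi^2\ne1$, the component at $\ell$ is a principal series with inertial characters $\chi,\chi^{-1}$. If $\chi^2=1$, it is the twist by $\chi$ of a representation with an Iwahori-fixed vector. In both cases local–global compatibility [Ca] gives $(\tau_n-\chi(\delta))(\tau_n-\chi(\delta)^{-1})=0$. On the Eisenstein summand of an open modular curve, Galois acts through one of the two inducing characters, so the same identity holds. This proves (6).

By Step 3, (6) holds on $P$. There it reads $(\tau-1)^2\tau^{-1}=\epsilon^2$. Since $\tau\equiv1+\epsilon c(\tau)\bmod\epsilon^2$ and $P$ is free, we get $c(\tau)^2=1$. In particular $\lim c(\tau)\neq0$.

*Step 6: the cycle lifts.* Put $Q_n=P_n\otimes V_2^\circ\otimes V_3^\circ(2)$. Let $z_n$ be the image under $\beta_n$ of a cocycle representing
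$$(1\otimes\varphi_2\otimes\varphi_3)\,\mathrm{AJ}(e\,\mathrm{cl}(Y^\sharp))\in H^1\big(G_{S\cup\ell_n},H_n\otimes V_2^\circ\otimes V_3^\circ(2)\big).\tag{7}$$
We compute $z\bmod\epsilon$ by applying $\psi$. By Proposition 4.1, it is cohomologous to
$$p^Ce(f)\,(a_1a_2a_3-a_1^2-a_2^2-a_3^2+4)\,\kappa .$$
The scalar is nonzero by (5). Lemma 3.2 now gives a tame cocycle $x$ with the required residue.

*Step 7: the condition at $p$.* The level at $p$ is fixed. So only finitely many inertial types at $v\mid p$ occur in the $H_n\otimes L$, by local–global compatibility at $p$ [Sa]. These representations are therefore semistable over one finite extension of $F_v$, and their Hodge–Tate weights are bounded.

The extension defined by (7) is de Rham, by §4.1. A de Rham extension of semistable representations is semistable [Be, §6]. Apply Lemma 3.1 to its quotient $Q_n\oplus O/p^n$. The limit extension is de Rham, so $[x_v]\in H^1_g(F_v,M)$ by Lemma 3.2. ∎

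## 5. Proof of Theorem A

Let $\mathfrak a$ be the sum of the $\mathrm{ad}^0V_i$ over the non-CM forms $f_i$. For such a form, the Zariski closure of the Galois image contains $\mathrm{SL}(V_i)$, so $\mathrm{ad}^0V_i$ is irreducible. Since $V_i$ is odd and has distinct Hodge–Tate weights, both sides of (3) equal $[F:\mathbf Q]$ for $\mathrm{ad}^0V_i$.

Let $\Sigma$ be the set of $\sigma\in G'$ that satisfy $V^\sigma=0$ and have distinct eigenvalues on each $V_i$. It is nonempty, by Lemma 2.3 applied to $V\oplus V_1\oplus V_2\oplus V_3$. It is stable under conjugation. It is stable under $G_0$, because $G_0$ acts on each $V_i$ by scalars.

For $\sigma\in\Sigma$, each $(\mathrm{ad}^0V_i)^\sigma$ is a line. So (b) follows from the irreducibility of $\mathrm{ad}^0V_i$. Condition (d) follows from Proposition 4.2, applied to each non-CM factor in turn.

It remains to check (a). This is clear if $V$ is irreducible. Otherwise no form has CM, and $\mathfrak a=\mathfrak{sl}_2^3$. Extend scalars to $\bar L$. By Goursat's lemma we can choose bases $e_\pm$ of the $V_i$ so that the Zariski closure of the Galois image contains the diagonal $\mathrm{SL}_2$.

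Let $V'\ne0$ be a subrepresentation. Both $V'$ and $\mathfrak aV'$ are stable under this $\mathrm{SL}_2$. The vectors $e_{-++},e_{+-+},e_{++-}$ generate $V$ under $\mathrm{SL}_2$, so it suffices to show that they lie in $\mathfrak aV'$. The space $V'$ contains a highest weight vector, and there are two cases.

* If $e_{+++}\in V'$, apply the three lowering operators.
* Otherwise $V'$ contains a nonzero vector $\gamma_1e_{-++}+\gamma_2e_{+-+}+\gamma_3e_{++-}$ with $\sum\gamma_i=0$. At least two $\gamma_i$ are nonzero. The diagonal matrices in $\mathfrak a$ separate the three terms, so $\mathfrak aV'$ contains two of the three vectors. A raising operator gives $e_{+++}\in\mathfrak aV'$. By $\mathrm{SL}_2$-stability, $\mathfrak aV'$ contains the sum of the three vectors, and hence the third.

Corollary 2.2 now gives Theorem A. ∎

## 6. Proof of Theorem B

Here $F=\mathbf Q$ and $(f_1,f_2,f_3)=(f,g,h)$. Cohomology groups written without a field are those of $G_p=G_{\mathbf Q_p}$.

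### 6.1. Local preliminaries and the reciprocity law

The $p$-stabilizations give $G_p$-stable lines $V_i^+\subset V_i$. Put $V^f=V_1^+\otimes V_2\otimes V_3(2)$. Let $V^b\subset V$ be the sum of the three subspaces obtained by replacing two of the factors $V_i$ by $V_i^+$. Both $V^f$ and $V^b$ are Lagrangian, and $\dim(V^f\cap V^b)=3$.

All Jordan–Hölder factors of $V|_{G_p}$ are crystalline characters of weight $-1$. So every subquotient $W$ has $H^0(W)=H^2(W)=0$ and $h^1(W)=\dim W$. Thus $H^1(V^f)$ and $H^1(V^b)$ are Lagrangian subspaces of $H^1(V)$.

Since $k\ge l+m$, the Hodge–Tate weights of $V^f$ are positive and those of $V/V^f$ are not. So $H^1_f(V)=H^1(V^f)$. Let $\mathrm{Sel}^b\subset H^1(\mathbf Q,V)$ be the subspace of classes whose localization at $p$ lies in $H^1(V^b)$. Recall that $H^1(\mathbf Q_v,V)=0$ for $v\ne p$, by purity.

We use the three-variable class of Bertolini, Seveso and Venerucci, restricted to the line of weights $(k,l+u,m+u)$. Here $u$ runs over a small disc around $0$, with ring of bounded integral functions $\Lambda\cong O[[X]]$, where $X$ is proportional to $u$.

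**Construction** [BSV, §8.1]. The class is obtained by the procedure of §4.1 on a modular curve with Iwahori level at $p$. The sheaves $\mathcal F_2,\mathcal F_3$ come from $\Lambda$-modules of homogeneous locally analytic functions. The maps $\varphi_2,\varphi_3$ are Hecke eigenmaps to lattices in the representations $\mathbf V_2,\mathbf V_3$ of the Hida families through $g,h$. The invariant section is
$$\mathrm{Det}(x,y,z)=\det(x,y)^{\frac{k+l-m-2}2}\det(x,z)^{\frac{k+m-l-2}2}\det(y,z)^{\frac{l+m-k-2}2+u},$$
extended by zero where $\det(y,z)$ is not a unit. It is a polynomial of degree $k-2$ in $x$, so we may take $\mathcal F_1$ to be the classical sheaf.

**Reciprocity law** [BSV, Theorems A and B]. The specialization $\kappa$ at $u=0$ lies in $\mathrm{Sel}^b$. If the central $L$-value is nonzero, then for suitable test vectors $\kappa_p\notin H^1_f(V)$. There is no exceptional zero, since $p$ does not divide the levels.

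Fix such a $\kappa$, and choose its cocycle so that $\kappa(G_p)\subset V^b$.

**Proposition 6.1.** $\mathrm{Sel}^b=L\kappa$.

This implies Theorem B, as follows. We have $H^1(V^b)=H^1(V^f\cap V^b)\oplus L\kappa_p$. Let $s\in H^1_f(\mathbf Q,V)$. Then $s_p$ is orthogonal to $\kappa_p$ by global reciprocity. It is orthogonal to $H^1(V^f\cap V^b)$ because $H^1(V^f)$ is isotropic. So $s_p\in H^1(V^b)^\perp=H^1(V^b)$, and therefore $s\in L\kappa$. Since $\kappa_p\notin H^1_f(V)$, we get $s=0$.

### 6.2. Proof of Proposition 6.1

Take $\mathfrak a=\mathrm{ad}^0V_1$. Let $\Sigma$ be the set of $\sigma\in G'$ with $V^\sigma=0$ and distinct eigenvalues on $V_1$. Conditions (a) and (b) hold as in §5, using Lemma 2.3 for $V\oplus V_1$.

Let $\mathfrak b\subset\mathfrak a$ be the stabilizer of $V_1^+$. It preserves $V^b$, so $M^+=V^b\oplus\mathfrak b$ is a $G_p$-stable subspace of $M$. Define $\mathcal L_p\subset H^1(M)$ to be the image of those classes in $H^1(M^+)$ that map into $H^1_f(\mathfrak a)$.

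Then $\mathrm{Sel}^b$ embeds in $H^1_{\mathcal L}(\mathbf Q,M)$. Also $\dim\Phi\le1$, since $V$ is irreducible. By Theorem 2.1 it suffices to check (c) and (d).

*Condition (c).* The character $\mathfrak a/\mathfrak b$ has Hodge–Tate weight $1-k<0$. So $H^1(\mathfrak b)\to H^1(\mathfrak a)$ is injective and $h^0(\mathfrak b)=h^0(\mathfrak a)$. The image of $H^1(V^b)$ in $H^1(M^+)$ has dimension $4-h^0(\mathfrak b)+h^0(M^+)$. Also $h^1_f(\mathfrak a)=1+h^0(\mathfrak a)$. Therefore
$$\dim\mathcal L_p\le5+h^0(\mathbf Q_p,M).$$
Since $h^0(\mathbf R,M)=4+1$, condition (c) holds.

*Condition (d).* Let $\sigma\in\Sigma$. Proposition 4.1 uses only that $\mathrm{Det}$ is preserved by degeneracy maps away from $p$, so it holds for the $\Lambda$-adic sheaves. The curves are affine, so we may take $e_2=e_3=1$. Formula (7) then defines $\Lambda$-adic classes.

Steps 1–5 of Proposition 4.2 concern only the first factor. Step 6, specialized at $u=0$, gives a tame cocycle $x$ at $\sigma$ whose residue has nonzero image in the line $\mathfrak a^\sigma$. We must show that $[x_p]\in\mathcal L_p$.

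By Lemma 3.1, the deformation $\bar V_1=[P_n]\otimes_RL$ of $V_1|_{G_p}$ is de Rham. So its class lies in $H^1_g(\mathfrak a)=H^1_f(\mathfrak a)$. By (BK), $H^1_g(\mathfrak a/\mathfrak b)=0$. Hence $V_1^+$ lifts to a $G_p$-stable free rank one submodule of $\bar V_1$ over $L[\epsilon]/\epsilon^2$.

This submodule and the ordinary filtrations of $\mathbf V_2,\mathbf V_3$ define, as before, a submodule
$$\bar{\mathbf V}^b\subset\bar{\mathbf V}=\bar V_1\otimes\mathbf V_2\otimes\mathbf V_3(2).$$
Restrict the $\Lambda$-adic cocycles to $G_p$ and take their limit, using the free modules $P_n'$ from the proof of Lemma 3.1. Modulo each power of the maximal ideal of $\Lambda$ there are only finitely many possible cocycles, so the limit is continuous. We obtain a class $\bar{\mathbf z}\in H^1(\bar{\mathbf V})$, and its formation commutes with specialization. Let $\bar{\mathbf z}^-$ be its image in $H^1(\bar{\mathbf V}/\bar{\mathbf V}^b)$.

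Let $u$ be a large positive integer in the disc, divisible by $2(p-1)$. Then the weights are balanced. The function $\mathrm{Det}$ is polynomial on each residue class modulo $p$. So it comes from classical sheaves on a fixed finite cover of $p$-power level, and the specialization of (7) at $u$ is de Rham by the argument of §4.1. As in Step 7, $\bar{\mathbf z}_u$ is de Rham.

The quotient $\bar{\mathbf V}_u/\bar{\mathbf V}^b_u$ has weight $-1$ and nonpositive Hodge–Tate weights. So its $H^1_g$ vanishes by (BK). Hence $\bar{\mathbf z}^-$ specializes to zero at infinitely many points.

The module $H^1(\bar{\mathbf V}/\bar{\mathbf V}^b)$ is finitely generated over the principal ideal domain $\Lambda[1/p]$. Its fibres inject into the cohomology of the specializations. So $\bar{\mathbf z}^-$ is divisible by infinitely many primes, and is therefore torsion. The module has no $X$-torsion, because $H^0(V/V^b)=0$. Thus $\bar{\mathbf z}^-$ is killed by a function that does not vanish at $0$. So it specializes to zero at $u=0$ as well.

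Choose the basis of $\bar V_1$ so that the lifted line is $V_1^+\otimes L[\epsilon]/\epsilon^2$. We have shown that $\bar z$ is cohomologous to a cocycle with values in $V^b\otimes L[\epsilon]/\epsilon^2$. Since $H^0(V/V^b)=0$, the coboundary needed can be taken divisible by $\epsilon$. These two changes alter $x_p$ by a coboundary, and afterwards $x_p$ takes values in $M^+$. Its image in $H^1(\mathfrak a)$ lies in $H^1_f(\mathfrak a)$, as shown above. So $[x_p]\in\mathcal L_p$. ∎

## 7. Proof of Theorem C

Let $V=\operatorname{Ind}_E^FW=W\oplus W^c$. It is irreducible and isomorphic to $V^*(1)$. Let $\kappa$ correspond to $c_1$ under Shapiro's lemma. The norm relation shows that $c_1$ is de Rham, so $\kappa\in H^1_f(F,V)$.

Let $X_0=\mathrm{diag}(1,-1)\in\operatorname{End}V$ and $\mathfrak a=LX_0$. This is the quadratic character of $E/F$, so both sides of (3) are zero. Take $F'=E$ and $\Sigma=\{\sigma\in G':V^\sigma=0\}$. Then (a) is clear, and (b) follows from Lemma 2.3.

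Given $\sigma\in\Sigma$, choose split primes $\ell_n$ whose Frobenius elements tend to $\sigma$ sufficiently fast. The inertia group at $\lambda_n$ in $\operatorname{Gal}(E[\ell_n]/E)$ has the fixed index $h_0=[E[1]:E]$. It is cyclic of order $(N\ell_n-1)/u_n$ with $u_n$ bounded, and complex conjugation inverts it. Taking the discrete logarithm of $(g/g^c)^{h_0}$ gives a character
$$\chi_n:\operatorname{Gal}(E[\ell_n]/E)\to\mathbf Z/p^n,\qquad \chi_n^c=-\chi_n,\qquad \chi_n(\tau_n)=2h_0 .$$

Let $Q_n$ be the induction to $G_F$ of $W^\circ\otimes(O/p^n)[\epsilon]/\epsilon^2$ twisted by $1+\epsilon\chi_n$. Use a complex conjugation as coset representative. Then $G_F$ acts by $(1+\epsilon c)\rho$, where $c$ takes values in the line of $X_0$ and equals $\chi_nX_0$ on $G_E$.

By Shapiro's lemma, $c_{\ell_n}$ gives a cocycle $z_n$ with values in $Q_n$. By the norm relation, $z\bmod\epsilon$ is cohomologous to $\det(1-\sigma|W)\,\kappa$, and this scalar is nonzero.

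The extension $E[\ell_n]/E$ is unramified above $p$. So the argument of Step 7 shows that the limit extension is de Rham. Lemma 3.2 gives (d), and Corollary 2.2 gives $\dim H^1_f(E,W)=\dim H^1_f(F,V)=1$. ∎
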